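\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{a4wide}
\title{\it Small points and Poincar\'e bi-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bb}{\mathfrak b}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

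\begin{document}
\maketitle

\noindent
This note has three points of departure.

\medskip
i) Bertrand \cite{Be} found that Ribet sections violate the relative Manin--Mumford conjecture for semi-abelian schemes. He also showed that they are special subvarieties of a Poincar\'e bi-extension, as Conjecture 1.3 of Pink \cite{Pk} requires. They are the only counter-examples in one-parameter families of semi-abelian surfaces \cite{BMPZ}. See \cite{BS} for Pink's conjecture on the bi-extension of a CM elliptic curve, and \cite{BE,GH} for the special subvarieties in general.

\smallskip
ii) Pink's conjecture was proved for abelian varieties in \cite{O1}. According to \cite{DO}, proofs for all mixed Shimura varieties have since been announced by Alp\"oge and a collaborator, and in \cite{O2}, which I have not consulted and do not use. That conjecture concerns points lying {\it on} special subvarieties. Its Bogomolov form, which concerns points at small height {\it from} them, is a stronger statement. In a fixed group it is known for torsion points \cite{Ul,Z2,DP}, for groups of finite rank \cite{Po,Re}, and for certain curves and non-degenerate subvarieties \cite{Ha,Vi,Ma}. In families it contains the relative Bogomolov conjecture, for which see \cite{DGH,K3,ND}.

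\smallskip
iii) We prove the Bogomolov form of Pink's conjecture, in all dimensions, for every torus torsor over a fixed abelian variety. This covers tori and all Poincar\'e bi-extensions of an abelian variety over $\Qb$. It yields the relative Bogomolov conjecture, corrected by Ribet sections, for semi-abelian schemes with constant abelian part, and the Zilber--Pink--Bogomolov statement for semi-abelian varieties. The use of several height scales, and of auxiliary varieties over fields of bounded degree, is found in \cite{O1}, whose method is enough when there is no torus. What is new is the toric part. There the height attached to a Ribet variety is not semipositive, and the corresponding foliation is not holomorphic.

\section{Ribet varieties are the only obstruction for small points ...}

\begin{Theorem}
Let $P$ be a torus torsor over an abelian variety, in the sense explained below, and let $X\subset P$ be an irreducible subvariety, all defined over $\Qb$. Assume that $X$ lies in no proper special subvariety. Then there is an $\epsilon>0$ such that
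$$\{x\in X(\Qb):\ \dist(x,S)\le\epsilon\ \text{ for some special $S$ with } \codim S>\dim X\}$$
is not Zariski dense in $X$.
\end{Theorem}

Here is the setting. Fix $\Qb\subset\C$. Let $A$ be an abelian variety, $\Lambda$ a lattice, and $\chi\mapsto L_\chi$ a homomorphism from $\Lambda$ to the group of symmetric rigidified line bundles on $A$. A point $x$ of the {\it torsor} $P$ consists of a point $\pi(x)\in A$ and of non-zero vectors $e_\chi(x)$ in the fibres of the $L_\chi$ at $\pi(x)$, depending multiplicatively on $\chi$. Multiplication by $N$ lifts to $[N]:(a,e_\chi)\mapsto(Na,e_\chi^{N^2})$. Passing from $\Lambda$ to $2\Lambda$ is an isogeny which affects none of our statements. So we assume that each $L_\chi$ is the square of a symmetric bundle. It is then determined by its class $c(\chi)\in\NS(A)$, which we view as a Hermitian form on $\Lie A$.

Let $B\subset A$ be an abelian subvariety, and let $\Lambda'\subset\Lambda$ be a saturated subgroup with $c(\chi)|_B=0$ for $\chi\in\Lambda'$. The equations $\pi(x)\in B$ and $e_\chi(x)=1$ $(\chi\in\Lambda')$ define a {\it sub-torsor} $P_{B,\Lambda'}$, with lattice $\Lambda/\Lambda'$. The {\it special subvarieties} are the components $S$ of the $[N]^{-1}P_{B,\Lambda'}$. They have codimension $\codim B+\rk\Lambda'$.

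The canonical metrics of the $L_\chi$ give local heights
$$\lambda_{\chi,v}(x)=-\log\|e_\chi(x)\|_v,\qquad \lambda_v(x)\in{\rm Hom}(\Lambda,\R).$$
We omit $v$ for the place given by $\Qb\subset\C$. Sums over places carry the usual weights. Fix a polarization $\Theta$ and a Euclidean norm on $\Lambda_\R$. Let $\theta_B\in\NS(A)_\R$ be the square of the distance to $\Lie B$, and let $|\lambda|_{\Lambda'}$ be the norm of the restriction of $\lambda$ to $\Lambda'_\R$. We set
$$h(x)=\hat h_\Theta(\pi x)+\sum_v|\lambda_v(x)|,\qquad
\dist(x,S)=\hat h_{\theta_B}(\pi x)+\sum_v|\lambda_v(x)|_{\Lambda'} .$$
This distance vanishes on $S$. If $\dist(y,S)=0$, then
\begin{equation}\label{near}
\dist(x,S)\le \hat h_\Theta(\pi x-\pi y)+\sum_v|\lambda_v(x)-\lambda_v(y)| .
\end{equation}

The main example is the Poincar\'e bi-extension ${\cal P}$ over $A\times\hat A^r$, with $\Lambda=\Z^r$. The fibre of $L_\chi$ at $(p,q)$ is that of the Poincar\'e bundle at $(p,\sum\chi_iq_i)$. The fibre of $\cal P$ above $q\in\hat A^r$ is the extension $G_q$ of $A$ by $\G_m^r$. On $G_q$, the $\lambda_v$ are additive, and
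$$\hat h_G(x)=\hat h(p(x))+\sum_v|\lambda_v(x)|$$
is the canonical height.

Now let $G$ be an extension of $A\times T$ by $\G_m^r$ over a variety $T/\Qb$, with classifying map $i:G\to\cal P$. Call $\chi$ a {\it Ribet character} for $X\subset G$ if, for some $N$, the image $[N]i(X)$ lies over an abelian subvariety on which $L_\chi$ is trivial, and satisfies $e_\chi=1$. In the example of \cite{Be}, that abelian subvariety is the graph of an antisymmetric isogeny.

\begin{Theorem}
Let $X\subset G$ be an irreducible subvariety over $\Qb$ whose projection to $A$ lies in no proper algebraic subgroup. Let $\varrho$ be the rank of its group of Ribet characters. If $\{x\in X(\Qb):\hat h_G(x)\le\epsilon\}$ is Zariski dense in $X$ for every $\epsilon>0$, then
$$\dim X\ge\dim A+r-\varrho .$$
\end{Theorem}

\begin{Theorem}
Let $G/\Qb$ be a semi-abelian variety, $\Gamma\subset G(\Qb)$ a subgroup of finite rank, and $X\subset G$ an irreducible subvariety over $\Qb$ lying in no translate of a proper algebraic subgroup. For some $\epsilon>0$, the points of $X$ of the form $\gamma+y+s$ are not Zariski dense in $X$, where $\gamma\in\Gamma$, $y$ lies in an algebraic subgroup of codimension $>\dim X$, and $\hat h_G(s)\le\epsilon$.
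\end{Theorem}

We first deduce these two statements from Theorem 1.

\smallskip\noindent
$\bullet$ For Theorem 2, take a special subvariety of least dimension containing $i(X)$. After applying some $[N]$, it is a sub-torsor $P={\cal P}_{B,\Lambda'}$, and no proper special subvariety of $P$ contains the image of $X$. Here $B$ surjects onto $A$, and $\rk\Lambda'\le\varrho$. All the $c(\chi)$ vanish on the neutral component of $B\cap(0\times\hat A^r)$. Together with the full lattice $\Lambda/\Lambda'$, this component defines a special subvariety $S$ of $P$ of codimension $\dim A+r-\rk\Lambda'$. We have $\dist(\cdot,S)\ll\hat h_G$, so Theorem 1 gives $\codim S\le\dim X$.

\smallskip\noindent
$\bullet$ For Theorem 3, write $G=G_q$ and let $\Gamma$ lie in the division hull of $\gamma_1,\dots,\gamma_m$. The point $\underline\gamma=(\gamma_i)$ belongs to the $m$-th fibre power of $\cal P$ over $\hat A^r$. Let $P_\gamma$ be a special subvariety of least dimension through it. After applying $[N]$, which is an isogeny $G_q\to G_{Nq}$, we may assume that $P_\gamma$ is a sub-torsor. Put $P={\cal P}\times_{\hat A^r}P_\gamma$.

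Then $X\times\{\underline\gamma\}$ lies in no proper special subvariety of $P$. Indeed, such a subvariety gives a homomorphism of the abelian base, or a function $e_\chi$ with $c(\chi)=0$, which is torsion on $X\times\{\underline\gamma\}$. Along $G$ it is a translate of a homomorphism, and is constant on $X$. So it comes from $P_\gamma$, against minimality.

Let $x=\gamma+y+s\in X$, with $M\gamma=\sum a_i\gamma_i$ and $My$ in a connected subgroup $H$. Let $B_H$ be the image of $H$ in $A$, and $\Lambda_H$ the group of characters trivial on $H\cap\G_m^r$. For $\chi\in\Lambda_H$, the subgroup $H$ splits the push-out of $G$ by $\chi$ over $B_H$. Hence $\sum\chi_iq_i$ restricts trivially to $B_H$, and $\lambda_{\chi,v}=0$ on $H$. Let $B'\subset\hat A^r$ be the neutral component of the group defined by these conditions on $q$. Pull back the pair $(B_H\times B',\Lambda_H)$ by the map $(x,\underline\gamma)\mapsto Mx-\sum a_i\gamma_i$ from $P$ to $\cal P$. We get a special subvariety of $P$ of codimension $\ge\codim H$, at distance $0$ from $(x-s,\underline\gamma)$. By (\ref{near}), its distance from $(x,\underline\gamma)$ is $\ll\hat h_G(s)$, with a constant independent of $x$. Theorem 1 now applies.

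\bigskip\noindent
{\bf Remark 1}: i) The curve of \cite{Be} has $\dim X=\dim A=r=\varrho=1$, so the term $\varrho$ in Theorem 2 is needed.

\smallskip
\qquad ii) When $A$ has complex multiplication, $\cal P$ is a mixed Shimura variety, and its special subvarieties are the ones defined above \cite{BE,GH}. The case of distance $0$ in Theorem 1 is then Pink's conjecture for $\cal P$ over $\Qb$. In view of \cite{O2}, no novelty is claimed for that case.

\section{... by a count of differential forms, ...}

A {\it quotient} $P'$ of $P$ is given by $A/B$ and a saturated $\Lambda'\subset\Lambda$ such that $B$ lies in the kernel of $c(\chi)$ for all $\chi\in\Lambda'$. There are countably many quotients. Put
$$\Omega(P)=(\Lie A)^*\oplus\Lambda_\C ,$$
and view $\chi$ as the $(1,0)$-form $\partial\lambda_\chi$. Then $\Omega(P)$ is a real-analytic frame for the holomorphic cotangent bundle of $P(\C)$. A quotient is determined by $\Omega(P')\subset\Omega(P)$. The sum of two such subspaces again belongs to a quotient, whose height is comparable to the sum of the two heights.

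A {\it system} is a pair $R=(\bb,\Xi)$, where $\bb\subset\Lie A$ is the kernel of an element of $\End(A)_\R$, and $\Xi\subset\Lambda_\R$ is a subspace with $c(\chi)|_\bb=0$ for all $\chi\in\Xi$. We identify $R$ with the subspace $R_1\oplus\Xi_\C$ of $\Omega(P)$, where $R_1=\bb^\perp$. The orthogonal projector onto $\bb$ lies in $\End(A)_\R$, so the square $\theta_R$ of the distance to $\bb$ lies in $\NS(A)_\R$. Systems are stable under limits in Grassmannians, products, pull-backs, and intersection with the $\Omega(P')$. Each special subvariety $S$ has a system $R(S)$, of dimension $\codim S$.

Let $X\subset P$ be an irreducible complex subvariety. A {\it general} point is a point of a suitable dense open subset of its smooth locus, for the usual topology. We write $K_x(R,X)$ for the kernel of $R\to T_x^*X$, and $\rk(R,X)$ for the rank of this map at a general point. We say that $R$ {\it spans} $X$ if this rank is $\dim X$. We write $\Ann(X)\subset\Omega(P)$ for the forms vanishing identically on $X$. We say that $X$ is {\it generating} if $\pi(X)$ lies in no proper algebraic subgroup.

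\begin{Lemma}\label{ax}
{\rm (i)} If $X$ is generating, then $\Ann(X)=\Omega(P')$ for a quotient $P'$, in which $X$ maps to a point.

{\rm (ii)} Let $X=\prod X_j\subset P=\prod P_j$, with all $X_j$ generating, and let $R$ be a system on $P$. There is a product of quotients $p:P\to P'=\prod P'_j$ such that $K_x(R,X)\subset\Omega(P')$ for general $x$, and $R\cap\Omega(P')$ spans the closure of $p(X)$.
\end{Lemma}

We postpone the proof to the end of the section. A {\it scaled sequence} in $P=\prod P_j$ consists of points $z_n=(z_{j,n})\in P(\Qb)$ and of square integers $H_j=H_{j,n}\ge1$ such that
$$h(z_{j,n})=O(H_j),\qquad H_j/H_{j+1}\to0 .$$
We also require that $(z_{j,n})_n$ be a generic sequence in a generating subvariety $V_j\subset P_j$ over $\Qb$: it eventually leaves every proper closed subset of $V_j$. Put $V=\prod V_j$. Let $\delta=\delta_n$ be the dilation which multiplies $\Lie A_j$ by $H_j^{-1/2}$, and $\Lambda_j$ and its dual by $H_j^{-1}$. Thus $\delta^*c(\chi)=c(\delta\chi)$. A system $R$ is a {\it relation} if
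$$\hat h_{\delta^*\theta_R}(\pi z_n)+\sum_v|\delta\lambda_v(z_n)|_\Xi\longrightarrow0 .$$
Subsystems of relations are relations, and $R\cap\Omega(P')$ is a relation for the image sequence in a product of quotients $P'$. The heart of the paper consists of the next two statements.

\begin{Proposition}\label{high}
Assume that all $H_j\to\infty$. Let $\Omega_j^\low$ be the sum of the $\Omega(P'_j)$, over the quotients $p_j:P_j\to P'_j$ with $\liminf h(p_jz_{j,n})/H_j=0$. If $R$ is a relation, then $K_x(R,V)\subset\bigoplus\Omega_j^\low$ for general $x\in V$.
\end{Proposition}

\begin{Proposition}\label{bdd}
Assume that $j=0,\dots,m$ and $H_0=1$. If $R$ is a relation and $x\in V$ is general, then the $0$-th component of each element of $K_x(R,V)$ lies in $\Ann(V_0)$.
\end{Proposition}

Let us show that they imply Theorem 1. Suppose that it fails. Then there are a generic sequence $x_n\in X(\Qb)$ and special subvarieties $S_n$, of a constant codimension $>\dim X$, with $\dist(x_n,S_n)\to0$.

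\step{The scales.} Extract a subsequence so that the ratios of the quantities $1+h(p(x_n))$, for all quotients $p$, converge in $[0,\infty]$. For each order of growth that occurs, there is a largest quotient with at most that growth. We obtain a tower
$$P=P_m\to\dots\to P_0$$
and scales $1=H_0,H_1,\dots,H_m$, with $H_j$ of the order of the height in $P_j$. Here $P_0$ may be a point. The images $z_{j,n}$ of $x_n$ form a scaled sequence in $\prod P_j$. For $j\ge1$ we have $\Omega^\low_j=\Omega(P_{j-1})\subset\Omega(P_j)$. Put $\Omega^\low=\bigoplus_{j\ge1}\Omega_j^\low$.

\step{The relation.} Let $R_n$ be the system of those $\omega\in\bigoplus\Omega(P_j)$ such that the sum of the components of $\delta^*\omega$ lies in $R(S_n)\subset\Omega(P)$. After extraction, $R_n$ tends to a system $R$.

The pull-back of $\delta^*\theta_{R_n}$ to $A$ is bounded and vanishes where $\theta_{R(S_n)}$ does, so it is $\ll\theta_{R(S_n)}$. Likewise, a unit character in $R_n$ gives a character in $R(S_n)$ of bounded norm. The dilated heights of $z_n$ being bounded, it follows that $R$ is a relation.

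If $\omega\in\Omega(P_{j-1})$ is abelian or toric, then $R_n$ contains the element which has $\omega$ in place $j$ and a multiple $o(1)\,\omega$ in place $j-1$. So $R\supset\Omega^\low$, and $\dim R/\Omega^\low=\codim S_n$. On the other hand, the image of $\Omega^\low$ in $T^*_xV$ has codimension $\dim V_m=\dim X$. Therefore, at a general point $x$, there is a form
$$\kappa\in K_x(R,V),\qquad\kappa\notin\Omega^\low .$$

\step{The constant part.} By Lemma \ref{ax}, $\Ann(V_0)=\Omega(P_{-1})$ for a quotient $P_{-1}$ of $P_0$. The image $y$ of $V_0$ in $P_{-1}$ is a point lying in no proper special subvariety. We claim that $R\cap\Omega(P_{-1})=0$.

This system has height zero at $y$. If it had an abelian part, a non-zero real endomorphism would kill $\pi(y)\otimes1$, and then so would a non-zero endomorphism. Otherwise it consists of real characters with $c(\chi)=0$ and $\lambda_{\chi,v}(y)=0$ for all $v$. But the numbers $e_\chi(y)\in\Qb^\times$, for $\chi$ in a basis of $\ker c$, are multiplicatively independent, so their logarithmic embeddings are independent over $\R$. This proves the claim.

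Put $P_+=\prod_{j\ge1}P_j$. By Proposition \ref{bdd}, $\kappa=(\kappa_{-1},\kappa_+)$ lies in
$$R^-=R\cap\Omega(P_{-1}\times P_+).$$
By the claim, $\kappa_+\notin\Omega^\low$. In particular $m\ge1$.

\step{Conclusion.} Take $l>\dim P_{-1}$ subsequences of $(z_n)$, growing so differently that their $lm$ unbounded scales are successively negligible. They form a scaled sequence in $P_+^l$. Pull back $(R^-)^l$ to $P_{-1}\times P_+^l$ by the diagonal of $P_{-1}$, and intersect with $\Omega(P_+^l)$. Since $y$ is the same in all copies, we get a relation
$$R'=\Big\{(\omega^{(i)}_+)_i:\ \omega^{(i)}\in R^-,\ \sum_i\omega^{(i)}_{-1}=0\Big\}.$$
Choose forms $\kappa^{(i)}$ as above at $l$ general points, and a non-trivial dependence $\sum a_i\kappa^{(i)}_{-1}=0$. Then $(a_i\kappa_+^{(i)})_i$ is in the kernel of $R'$ and is not in $(\Omega^\low)^l$. This contradicts Proposition \ref{high}, and proves Theorem 1.

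\bigskip\noindent
{\it Proof of Lemma \ref{ax}.} In Appell--Humbert coordinates $(z,\ell)$, we have
$$\lambda_\chi=\tfrac12c_\chi(z,\bar z)-{\rm Re}\,\ell_\chi,\qquad 2\,\partial\lambda_\chi=c_\chi(dz,\bar z)-d\ell_\chi ,$$
where the bilinear form $c_\chi$ is a fixed multiple of $c(\chi)$. Replace $\bar z$ by an independent variable $\eta$. The pair $(z,\eta)$ describes the universal vector extension $\tilde A=(\Lie A\oplus\overline{\Lie A})/H_1(A,\Z)$. The form $c_\chi(dz,\eta)-d\ell_\chi$ is the algebraic connection form of $L_\chi$ over $\tilde A$. Its differential is $-c_\chi(dz\wedge d\eta)$.

For any irreducible $Y\subset P$, let $B_Y$ be the abelian subvariety generated by $\pi(Y)-\pi(Y)$. Let $\tilde Y\to Y$ be the affine bundle $\eta-\bar z\in\overline{\Lie B_Y}$. It is algebraic, since it lies over a coset of $\tilde B_Y$. {\it Every open piece of the section $\eta=\bar z$ is Zariski dense in $\tilde Y$.} Indeed, an algebraic equation satisfied by $(y,\bar z(y))$ is satisfied by $(y,\bar z(y'))$ for $y'$ near $y$. Moving $y'$ along loops, we can then add to $\eta$ any element of a lattice of $\overline{\Lie B_Y}$.

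\step{The space $\Ann(Y)$.} Write $B=B_Y$ and $\Lambda_B=\{\chi:c(\chi)|_B=0\}$. Over the coset of $B$ containing $\pi(Y)$, the torsor with lattice $\Lambda_B$ is principal homogeneous under a semi-abelian variety $G$. The forms in $(\Lie A)^*\oplus\Lambda_{B,\C}$ are invariant forms on it, and do not depend on $\eta$.

A form in $\Ann(Y)$ vanishes on $\tilde Y$. Differentiating in $\eta$, we see that its character lies in $\Lambda_{B,\C}$. So it vanishes on the subgroup $G'\subset G$ generated by the differences of the image of $Y$. Now $G/G'$ is a torus. For $\chi$ in its character group $\Lambda_Y$, the bundle $L_\chi$ is trivial on the coset and $\lambda_\chi$ is constant on $Y$. Hence
$$\Ann(Y)=(\Lie B_Y)^\perp\oplus\Lambda_{Y,\C}.$$
For $\chi\in\Lambda_Y$, the points $a$ such that $L_\chi$ is trivial on $a+B$ form an algebraic subgroup of $A$. If this subgroup is $A$ for all such $\chi$, then $B$ lies in the kernels of the $c(\chi)$, and $\Ann(Y)$ belongs to a quotient. This proves (i).

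\step{Proof of {\rm (ii)}.} By induction on $\dim P$, it suffices to find a proper product of quotients with $K_x\subset\Omega(P')$, assuming that $R$ does not span $X$. The kernel $K$ extends to an algebraic map from a Zariski open subset of $\tilde X$ to a Grassmannian. For fixed $\eta$, the forms of $R$ are closed and holomorphic. Through a general point $(x,\bar z)$ they thus define a leaf $U$ of positive dimension, on which $\eta$ is constant.

Let $(\omega_i)$ be a basis of $R$, and let $\sum f_i\omega_i$ be a local section of $K$, with character $\chi$. Differentiate the identity $\sum f_i\omega_i=0$ on $\tilde X$, and contract with a vector $\xi$ tangent to $U$. This gives
$$\sum\xi(f_i)\,\omega_i=\pm\,c_\chi(\xi,d\eta).$$
The left side lies in $T^*X$ and the right side in the span of $d\eta$, so both vanish. Thus $K$ is constant on $U$, hence on its Zariski closure, and $c_\chi(\xi,\overline{\Lie B_X})=0$.

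Fix $\kappa\in K_x$ and an index $j$. Let $U^\sharp\subset\tilde X_j$ and $Y_j\subset X_j$ be the Zariski closures of the images of $U$, and put $B=B_{Y_j}$. As $X$ is a product, the component $\kappa_j$ vanishes on $U^\sharp$, and so does its differential. This differential is $\pm\sum\beta_i\wedge d\eta_i$, where the $\eta_i$ are coordinates for a basis $(\varepsilon_i)$ of $\overline{\Lie B}$, and $\beta_i=c_{\chi_j}(dz,\varepsilon_i)$. The invariant forms $\beta_i$ and $d\eta_i$ vanish on $U$. Moreover the image of $U^\sharp$ generates a coset of $\tilde B$, because no proper algebraic subgroup of $\tilde B$ surjects onto $B$.

We now use Ax's argument \cite{Ax}: {\it linearly independent invariant forms on $\tilde B$ which vanish on $U$ remain independent over $\C(U^\sharp)$.} Indeed, differentiate a shortest dependence in which one coefficient is $1$. The differentials of the coefficients lie in the span of the forms. So the coefficients are constant on $U$, hence on $U^\sharp$, which is impossible.

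Therefore all $\beta_i$ vanish on $B$, that is, $\chi_j\in\Lambda_{B,\C}$. Then $\kappa_j$ does not depend on $\eta$ on $\tilde Y_j$, and we have proved that $K_x\subset\bigoplus\Ann(Y_j)$.

The pairs $(B_{Y_j},\Lambda_{Y_j})$ take countably many values. One value therefore occurs for a set of $x$ which is not negligible. This set projects densely to each $X_j$, so by the above the pairs define quotients $P_j'$. Their product is proper, because $\dim U>0$. The inclusion $K_x\subset\Omega(P')$ is expressed by the vanishing of real-analytic minors, so it holds for general $x$. \qed

\bigskip\noindent
{\bf Remark 2}: If $\Ann(X)=0$, the number $\epsilon$ of Theorem 1 depends only on $P$ and on the degree of $X$. This follows from the fibre power trick of \cite{St}. Let $(X_u)$ be an irreducible family containing such an $X$, and let $l$ exceed the dimension of its base. The closure of $\bigcup X_u^l$ has dimension $<l(\dim X+1)$ and lies in no proper special subvariety of $P^l$. Theorem 1 for this closure gives an $\epsilon$ valid for all $u$ outside a proper closed subset. Noetherian induction concludes.

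\section{... which holds at large heights ...}

We set up tools for both propositions, and then prove the first one. {\it Case} (a) is the situation of Proposition \ref{high}, and {\it case} (b) that of Proposition \ref{bdd}. From now on, limits and the words ``almost all $n$'' refer to a fixed non-principal ultrafilter.

\step{Loci.} Let $\K$ be the ultrapower of $\Qb$. We use its algebraically closed subfields formed by the sequences of height $o(H_j)$ (when $H_j\to\infty$), of height $O(H_j)$, or of bounded degree over $\Q$. Let $k_j$ be the first of these in case (a), and the last in case (b). Let $Z_j$ be the smallest $k_j$-subvariety containing the point $z_j\in P_j(\K)$. It is generating, and is represented by varieties $Z_{j,n}\ni z_{j,n}$ of bounded degree. Put $W=\prod Z_j$.

In case (b), $W_n$ and all fixed data are defined over a number field $K_n$ of bounded degree. Moreover, {\it $Z_j$ is defined over elements of height $O(H_j)$.} Indeed, the forms of a given degree vanishing at all $K_n$-conjugates of $z_{j,n}$ are spanned by forms over $K_n$. So they vanish on $Z_{j,n}$ for almost all $n$. The sequences of conjugates, which have height $O(H_j)$, are therefore Zariski dense in $Z_j$. In particular, $Z_0=V_0$ by Northcott's theorem.

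Let $F_j\subset k_j$ be a countable algebraically closed field of definition of $Z_j$, whose elements have height $O(H_j)$. An object over $F_j$ can be looked at in two ways: at almost every index $n$, or over $\C$ through a $\Qb$-embedding $\iota_j$ of $F_j(z_j)$. By spreading out, a cycle on $A_j$ has the same homology class in both pictures. Hence the same holds for intersection numbers of classes of $\NS(A)_\R$ with a product of such cycles. It also holds for the rank of $R_1$ on such a product, since these numbers determine it.

We can choose $\iota_j(z_j)$ to be any $\Qb$-generic point of $V_j(\C)$. We have $K_w(R,V)\subset K_w(R,W)$, and the first space is continuous near a general point of $V$. So {\it it suffices to prove both propositions with $V$ replaced by the complex variety $W$}. By Lemma \ref{ax}.(ii), we may moreover pass to a product of quotients where the relation at hand spans $W$.

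\step{Gauges.} A {\it gauge} is a pair $M=(\theta,\varphi)$, where $\theta\in\NS(A)_\R$, and $\varphi$ is the support function of a compact convex set $\Delta\subset\Lambda_\R$ containing $0$, such that $\theta+c(\chi)$ is nef for all $\chi\in\Delta$. We write $\theta$ for $(\theta,0)$, and $M\le M'$ if $\theta\le\theta'$ and $\varphi\le\varphi'$. We put $M_n=(\delta^*\theta,\varphi\circ\delta)$ and
$$h_M(z)=\lim\Big(\hat h_{\delta^*\theta}(\pi z_n)+\sum_v\varphi(\delta\lambda_v(z_n))\Big).$$

Call $M$ {\it rational} if $\theta$ is rational, $\Delta$ is a rational polytope, and $\theta+c(\Delta)$ is ample. Let $L_\theta$ be the symmetric $\Q$-bundle of class $\theta$, and multiply its canonical metric by $e^{-\varphi(\lambda_v)}$. Then $\pi^*L_\theta$ extends to a nef adelic $\Q$-line bundle, in the sense of \cite{Z1}, on a toric bundle compactifying $P$ (compare \cite{Hu}). Indeed, a multiple of it is generated by the $s/e_\chi$, where $\chi$ is a vertex and $s$ is a section of $L_\theta\otimes L_\chi$, and Tate's limit shows that its metric is a uniform limit of the associated Weil metrics. Its curvature on $P$ is $\theta+dd^c\varphi(\lambda)$, with $dd^c\lambda_\chi=c(\chi)$. Fix a rational gauge $N=(\Theta,\varphi_N)$, a sum of gauges $N_j$ on the $P_j$ whose polytopes contain $0$ in their interiors.

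Let $W'=\prod Z'_j$ be a product of varieties over the $F_j$, with rational maps to the $P_j$. Put $d=\dim W'$ and $\vol_n=\prod H_j^{-\dim Z'_j}$. For rational gauges, we set
$$\langle M_1\cdots M_d\rangle_{W'}=\lim\frac{M_{1,n}\cdots M_{d,n}\cdot W'_n}{\vol_n},\qquad
[M_0\cdots M_d]_{W'}=\lim\frac{\bar M_{0,n}\cdots\bar M_{d,n}\cdot W'_n}{\vol_n},$$
using geometric and (absolute) arithmetic intersection numbers respectively. These limits are non-negative and multilinear. They are monotone, because $M\le M'$ makes $M'-M$ the sum of a nef bundle and an effective adelic divisor. They are finite, because $M\ll N$ and the image of $Z'_{j,n}$ has bounded degree and height $O(H_j)$. By monotonicity they extend continuously to all gauges.

The dilation preserves the image in $\Lie A$ of each tangent space of $W'_n$. So $\langle\theta_1\cdots\theta_d\rangle_{W'}$ is the ordinary intersection number. For the same reason, if $e=\rk(R_1,W')$, the form $(\delta^*\theta_R)^{e+1}$ vanishes on $W'_n$. Hence, for $0<t<1$,
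\begin{equation}\label{upper}
\langle(\theta_R+tN)^d\rangle\ll t^{d-e},\qquad\langle(\theta_R+tN)^{d-1}N\rangle\ll t^{d-e-1}.
\end{equation}

We shall use Yuan's theorem (\cite{Yu}, Theorem 2.2; see \cite{YZ}, \S5.2 for the adelic version):

\smallskip\noindent
(Y) {\it If $\bar L,\bar L'$ are nef on a projective variety of dimension $d$ over a number field, and $\bar L^{d+1}>(d+1)\bar L^d\bar L'$, then a multiple of $\bar L-\bar L'$ has a non-zero section of norm $\le1$ at all places. In particular $(\bar L-\bar L')\bar Q^d\ge0$ for every nef $\bar Q$.}

\smallskip\noindent
Combined with the product theorem, it gives the following inequalities. They are proved in the Appendix.

\begin{Proposition}\label{vojta}
Let $d=\dim W$. In case {\rm (a)}, if $\langle M^d\rangle_W>d\,\langle M^{d-1}M'\rangle_W$, then $h_M(z)\ge h_{M'}(z)$. In case {\rm (b)}, we have $[M^{d+1}]_W\le(d+1)\langle M^d\rangle_W\,h_M(z)$.
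\end{Proposition}

The pair $(\theta_R,|\cdot|_\Xi)$ attached to a relation is not a gauge. However, since $c(\chi)$ vanishes on $\bb$, there is a $C$ such that $\pm tc(\chi)\le\frac12\theta_R+Ct^2\Theta$ for all $t>0$ and all $\chi\in\Xi$ of norm $\le1$. So
\begin{equation}\label{Mt}
M_t(R)=(\theta_R+Ct^2\Theta,\ t\,|\cdot|_\Xi)\quad\text{is a gauge, and}\quad h_{M_t(R)}(z)\le Ct^2h_N(z).
\end{equation}
We will let $t$ tend to $0$; a similar degeneration is used by K\"uhne \cite{K1,K2}. The error $t^2$ must be beaten by a gain of order $t$.

\step{The boundary.} Replace an open subset of each $Z_j$ by a smooth compactification over $F_j$ whose boundary has simple normal crossings. Let $\bar W$ be the product of these compactifications. The map $\pi$ extends to it. Each boundary divisor $E$ comes from one factor, and defines a linear form $b_E(\chi)={\rm ord}_E(e_\chi)$ on $\Lambda_\R$. Each stratum is a product.

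\begin{Lemma}\label{res}
Let $\alpha$ be a wedge product of $e$ elements of $(\Lie A)^*$, and let $\chi_1,\dots,\chi_k\in\Lambda_\R$, with $e+k=d$. Assume that, on the complex variety $W$,
$$\alpha\wedge\bar\alpha\wedge c(\chi_i)=0\ \text{ for all } i,\qquad\omega:=\alpha\wedge\partial\lambda_{\chi_1}\wedge\dots\wedge\partial\lambda_{\chi_k}\ne0 .$$
Then there are boundary divisors $E_1,\dots,E_k$ and a component $S$ of their intersection such that $\alpha|_S\ne0$ and $\det(b_{E_i}(\chi_l))\ne0$.
\end{Lemma}

\begin{proof}
We argue by induction on $k$, for any smooth projective variety with such a boundary. Let $k\ge1$. Near a boundary point, $\lambda_\chi=-\sum b_E(\chi)\log|w_E|+$ (a real-analytic function), where $w_E$ is an equation of $E$. So $\omega$ has smooth coefficient in a logarithmic frame.

Suppose that its residue along every $E$ is zero. The coefficient is then $O(\prod|w_E|)$. Let $\omega'$ be obtained from $\omega$ by omitting $\partial\lambda_{\chi_1}$. By the first hypothesis $\omega\wedge\bar\omega'$ is closed, so
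$$\omega\wedge\bar\omega=\pm\, d(\lambda_{\chi_1}\,\omega\wedge\bar\omega').$$
Integrate against cut-off functions whose differentials are bounded in the logarithmic frame and supported in shrinking neighbourhoods of the boundary. As $|\lambda_{\chi_1}|\prod|w_E|^{-1}$ is integrable, we get $\int\omega\wedge\bar\omega=0$, a contradiction.

So $\omega$ has a non-zero residue along some $E_1$. Change the basis $(\chi_i)$ so that $b_{E_1}(\chi_l)=0$ for $l\ge2$. The residue is then a multiple of $\omega'|_{E_1}$. Apply the induction hypothesis to $E_1$, which maps rationally to the torsor with lattice $\ker b_{E_1}$.
\end{proof}

The first hypothesis holds if the $\chi_i$ belong to a system $R$ and the factors of $\alpha$ generically span the image of $R_1$ in $T^*W$. Indeed, $c(\chi_i)$ lies in the ideal generated by $R_1$ and $\bar R_1$.

\begin{Lemma}\label{restr}
Let $S$ be a component of $E_1\cap\dots\cap E_k$, and let $P^S$ be the torsor over $A$ with lattice $\bigcap\ker b_{E_i}$. Let $R$ be a system such that $(b_{E_i}):\Xi\to\R^k$ is surjective. For all gauges $M_l$ on $P^S$, we have
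$$\langle M_t(R)^kM_1\cdots M_{d-k}\rangle_W\gg t^k\langle M_1\cdots M_{d-k}\rangle_S,\quad
[M_t(R)^kM_0\cdots M_{d-k}]_W\gg t^k[M_0\cdots M_{d-k}]_S,$$
with constants independent of $t$ and of the $M_l$.
\end{Lemma}

\begin{proof}
Choose $\chi_i\in\Xi$ of norm $\le1$, with $b_{E_i}(\chi_l)=0$ for $l\ne i$ and $b_{E_i}(\chi_i)=\beta_i>0$. Then $M_t(R)\ge D_i$, where $D_i$ has the same class $\theta$, and $\Delta=[0,t\chi_i]$. Approximate the $D_i$ by rational gauges with the same pattern of zeros, and the $M_l$ by rational gauges on $P^S$.

The bundle $D_{1,n}$ is the sum of a nef bundle and of an effective adelic divisor, with Green functions $\max(0,t\lambda_{\delta\chi_1,v})$. If $E_1$ comes from the $j$-th factor, this divisor contains the strict transform of $E_1$ with multiplicity $t\beta_1/H_j$. All the other gauges come from $P^{E_1}$, to which $E_1$ maps rationally. So removing $D_1$ and replacing $W$ by $E_1$ gives a lower bound, with a factor $t\beta_1$; the factor $1/H_j$ is absorbed by $\vol_n$. Repeat with $E_2,\dots,E_k$.
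\end{proof}

\noindent
{\it Proof of Proposition \ref{high}.} After the reduction above, $R$ spans $W$, and it suffices to show that $h_N(z)=0$. This is clear if $d=0$. Otherwise put $e=\rk(R_1,W)$, $k=d-e$ and $M_t=M_t(R)$. Lemma \ref{res} provides a stratum $S$ of codimension $k$ with $\langle\theta_R^e\rangle_S>0$, to which Lemma \ref{restr} applies. With (\ref{upper}), we obtain
$$\langle M_t^d\rangle_W\gg t^k,\qquad\langle M_t^{d-1}N\rangle_W\ll t^{k-1}.$$
So Proposition \ref{vojta} applies to $M'=C'tN$, for some $C'>0$ independent of $t$. By (\ref{Mt}), $C't\,h_N(z)\le Ct^2h_N(z)$ for all small $t$. Hence $h_N(z)=0$. \qed

\section{... and at bounded height.}

We now prove Proposition \ref{bdd}. Write $Y=Z_0=V_0$. By Lemma \ref{ax}.(i),
$$R^-=R\cap\Big(\Ann(Y)\oplus\bigoplus_{j\ge1}\Omega(P_j)\Big)=R_1^-\oplus\Xi^-_\C$$
is a system. So is $R^\flat=R_1\oplus\Xi^-_\C$, and both are relations. We will show that, at general points,
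$$K(R^\flat,W)\subset R^-\qquad\text{and}\qquad K(R,W)\subset R^\flat .$$
Together these inclusions give the proposition. The first rests on a comparison of measures in the manner of Ullmo and Zhang \cite{Ul,Z2}, as does the bounded scale in \cite{O1}. The second comes from a direct lower bound for an arithmetic intersection number.

We write $\theta=\theta_R$. The weight of the place $K_n\subset\C$ takes finitely many values, so it equals some $w>0$ for almost all $n$.

\step{Step 1: an abelian statement.} Let $W'=W'_+\times Y$ be a product as in \S3, of dimension $e$. We claim that
\begin{equation}\label{ab}
\langle\theta^e\rangle_{W'}>0\ \text{ and }\ [\theta^{e+1}]_{W'}=0\quad\Longrightarrow\quad\dim R_1/R_1^-=e-\rk(R_1^-,W').
\end{equation}
We may replace $W'$ by its image in $A$. Let $\varpi:\Lie A\to{\cal E}=\Lie A/\bb$ be the projection, and give $\cal E$ the Hermitian norm $\theta$. For $|s|<1$, the form
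$$\theta_s(\xi,\xi')=|\varpi\xi|^2+|\varpi\xi'|^2+2s\,{\rm Re}\,(\varpi\xi\,|\,\varpi\xi')$$
is a nef real class on $A\times A$, comparable to $\theta_0$. On $W'\times W'$, we therefore have $\langle\theta_s^{2e}\rangle>0$, and all arithmetic products of the $\theta_s$ vanish.

Let $\mu_s$ be the probability measure on $Y(\C)^2$ obtained by pushing forward $(\delta^*\theta_s)^{2e}$ and normalizing. The dilation only contributes a constant factor, and integration along the fibres only involves the homology class of $W'_{+,n}$. So $\mu_s$ is independent of $n$, and can be computed on the complex variety $W'$.

Let $f\ge1$ be a smooth function on $A_0(\C)^2$, viewed as a change of metric at the place $K_n\subset\C$. Let $\bar\Theta'$ be a canonically metrized polarization of $A_0^2$ such that $\bar\Theta'+f$ is nef. For small $\eta>0$, take
$$\bar L=\bar\theta_{s,n}+\eta(\bar\Theta'+f),\qquad\bar L'=\eta\bar\Theta'+\gamma,\qquad\gamma=\eta w\mu_s(f)-C\eta^2 .$$
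Expanding in $\eta$, we see that the hypothesis of (Y) holds for $C$ large. The conclusion with $\bar Q=\bar\theta_{s',n}$, which extends to real classes by continuity, gives $\eta w\mu_{s'}(f)\ge\gamma$. Letting $\eta\to0$ and exchanging $s$ and $s'$, we find that $\mu_s$ {\it does not depend on $s$}.

For general $x\in W'$, let $\xi_x\in\bigwedge^e\cal E$ be a unit vector representing $\varpi(T_xW')$. The density of $\theta_s^{2e}$ with respect to $\theta_0^{2e}$ at $(x,x')$ is a polynomial in $s$. Its coefficient of $s^{2e}$ is $\pm|(\xi_x|\xi_{x'})|^2$. For general $y\in Y$, let $\Pi_y$ be the mean of the projectors $\xi_x\xi_x^*$ along the fibre $W'_+\times\{y\}$, for the measure induced by $\theta^e$. It is continuous in $y$. Since $\mu_s$ is constant, ${\rm Tr}(\Pi_y\Pi_{y'})$ is independent of $(y,y')$. So ${\rm Tr}\,(\Pi_y-\Pi_{y'})^2=0$, and $\Pi_y$ is constant.

The image of $\Pi_y$ is the span of the $\xi_x$ for $x$ above $y$. All its elements are killed by the wedge product with $\varpi(T_yY)$. As this image is independent of $y$, we get $\varpi(T_yY)\subset\varpi(T_xW')$ for all general $x$ and $y$. The spaces $T_yY$ span $\Lie B_Y$, so $\varpi(\Lie B_Y)\subset\varpi(T_xW')$. Since $R_1={\cal E}^*$ and $R_1^-$ is the annihilator of $\varpi(\Lie B_Y)$, this is (\ref{ab}).

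\step{Step 2: $K(R^\flat,W)\subset R^-$.} We may assume that $R=R^\flat$ and, after passing to a quotient, that $R$ spans $W$. Put $e^-=\rk(R_1^-,W)$, $e^-+k=\rk(R^-,W)$, $e=d-k$ and $\theta^-=\theta_{R^-}$. Choose a generic basis of $T^*W$ made of $e^-$ elements of $R_1^-$, then $k$ elements of $\Xi$, then $e-e^-$ elements of $R_1$.

Lemma \ref{res} applies, because $R^-$ is a system. The $b_E$ coming from $Y$ vanish on $\Xi=\Xi^-$. So the stratum has the form $S=S_+\times\bar Y$. It has dimension $e$, and
$$\langle(\theta^-)^{e^-}\theta^{e-e^-}\rangle_S>0,\qquad\langle\theta^e\rangle_S>0,\qquad\rk(R_1^-,S)\ge e^- .$$
Put $M=M_t(R^-)+t\theta$ and $Q=\theta^-+t\theta\le M$. We have $h_M(z)\ll t^2$. By Lemma \ref{restr}, Proposition \ref{vojta} and (\ref{upper}),
$$t^k[Q^{e+1}]_S\ll[M^{d+1}]_W\ll t^{d-e^-+2}.$$
Now (Y), with $\bar L=\bar\theta_n$ and $\bar L'$ a constant, gives
$$[\theta^{e+1}]_S\,\langle Q^e\rangle_S\le(e+1)\langle\theta^e\rangle_S\,[\theta\,Q^e]_S\ll t^{-1}[Q^{e+1}]_S\ll t^{e-e^-+1}.$$
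As $\langle Q^e\rangle_S\gg t^{e-e^-}$, we get $[\theta^{e+1}]_S=0$. By (\ref{ab}),
$$\dim R/R^-=\dim R_1/R_1^-\le e-e^-=\rk(R,W)-\rk(R^-,W).$$
So $R$ and $R^-$ have the same kernel.

\step{Step 3: $K(R,W)\subset R^\flat$.} Again we may assume that $R$ spans $W$. Put $e=\rk(R_1,W)$, $e+k^-=\rk(R^\flat,W)$ and $k=d-e$. Suppose that the inclusion fails. This means that $\dim\Xi/\Xi^->k-k^-$.

Apply Lemma \ref{res} to a generic basis made of $e$ elements of $R_1$, then $k^-$ elements of $\Xi^-$, then $k-k^-$ elements of $\Xi$. We get a stratum $S=S_+\times S_0$, with $\langle\theta^e\rangle_S>0$, and a surjection $b=(b_{E_i}):\Xi\to\R^k$ with $\dim b(\Xi^-)\ge k^-$. Counting dimensions, we find a character
$$\chi_0\in\ker b,\qquad\chi_0\notin\Xi^- .$$
Let $E_1,\dots,E_{k_0}$ be those of the $E_i$ which come from $Y$. Choose $\chi_1,\dots,\chi_{k_0}\in\Xi$ such that $b(\chi_i)$ is a positive multiple of the $i$-th basis vector. Write $\lambda_i=\lambda_{\chi_i}$, and scale the $\chi_i$ so that
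$$\varphi:=(\lambda_0^2+\dots+\lambda_{k_0}^2)^{1/2}\le|\lambda|_\Xi .$$
Put $W'=S_+\times\bar Y$, of dimension $d'=e+k_0$. Then $M'=(\theta+Ct^2\Theta,t\varphi)\le M_t(R)$ is a gauge on $P^{W'}$. By Lemma \ref{restr}, Proposition \ref{vojta}, (\ref{upper}) and (\ref{Mt}),
$$t^{k-k_0}[M'^{\,d'+1}]_{W'}\ll[M_t(R)^{d+1}]_W\ll t^{k+2}.$$
We will contradict this, for small $t$, by proving that
\begin{equation}\label{gain}
[M'^{\,d'+1}]_{W'}\gg t^{k_0+1}.
\end{equation}

The bundle $\bar M'_n$ is the sum of a nef bundle and of an effective divisor with Green functions $t\varphi(\delta\lambda_v)$. So its top intersection number is at least
$$w\int_{W'_n(\C)}t\varphi(\delta\lambda)\,c_1(\bar M'_n)^{d'}.$$
This is immediate for rational gauges, and follows in general from the continuity of Monge--Amp\`ere measures under locally uniform convergence.

Where $\varphi\ne0$, the choice of $C$ shows that the curvature of $M'$ is at least $\frac12\theta$ plus $t$ times the Hessian of $\varphi$ evaluated on the $\partial\lambda_i$. Let $\alpha$ be any wedge product of $e$ elements of $R_1$. Computing the $k_0$-th power of the Hessian of a Euclidean norm, we find that the integrand is
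\begin{equation}\label{nu}
\gg t^{k_0+1}\varphi^{-k_0-1}\,|\nu|^2,\qquad
\nu=\alpha\wedge\sum_{i=0}^{k_0}(-1)^i\lambda_i\bigwedge_{l\ne i}\partial\lambda_l ,
\end{equation}
where $\alpha$ and $\lambda$ are to be replaced by their dilates. We now pass to the limit in charts of the factors $S_j$ $(j\ge1)$ of $S_+$.

\step{The charts.} The cycles $\pi_*S_{j,n}$ have bounded degree, so they converge to a cycle in $A_j(\C)$ with the same homology class. Choose components $S_j^\infty$ of these limits so that $\theta^e$ has positive integral over $\prod S_j^\infty\times S_0$. Then choose $\alpha$ non-zero on this product.

We claim that there are balls $U_j$ and charts $\psi_{j,n}:U_j\to S_{j,n}(\C)$ with the following properties:
\begin{itemize}
\item[--] $\pi\circ\psi_{j,n}$ converges uniformly to a chart of $S_j^\infty$;
\item[--] for each character $\chi$ of the $j$-th factor of $P^{W'}$, the function $\lambda_\chi\circ\psi_{j,n}$ is $O(H_j)$ and has bounded gradient.
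\end{itemize}

To see this, let $u$ be affine coordinates given by a linear projection of $A_j$, defined over $\Qb$, which is finite on the limit cycle and has image of the same dimension. Write $e_\chi=g\sigma$, where $\sigma$ is a rational section of $L_\chi$ over $\Qb$ which is generically a generator on each component of the limit cycle. The function $g$ on $S_j$ satisfies a minimal equation $\sum a_i(u)g^i=0$ over $F_j[u]$. There is also a non-zero $a\in F_j[u]$ outside whose zeros $u$ defines a finite \'etale covering by an open subset of $S_j$, on which all our maps are regular.

Each non-zero polynomial among $a$ and the $a_i$ is the product of a scalar in $F_j$ and of a sequence of polynomials with a non-zero limit. These scalars have bounded degree and height $O(H_j)$, so the logarithms of their absolute values are $O(H_j)$. Take a closed ball which avoids the zeros of the limit polynomials, and above which $\sigma$ is a generator on the limit cycle. Above this ball, $S_{j,n}$ splits into boundedly many branches. Their images in $A_j$ are bounded in affine coordinates, hence converge. The limits cover the limit cycle above the ball, so one of them is a chart of $S_j^\infty$.

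On that branch, at each point, two terms of the equation of $g$ have comparable size. So $\log|g|$ stays within $O(1)$ of one of finitely many constants, each of size $O(H_j)$. By connectedness, $\log|g|$ has bounded oscillation. Being pluriharmonic, it has bounded gradient on a smaller ball. Doing this for a basis of characters at once proves the claim.

\step{The limit.} Put $U=\prod U_j$, and use the coframe $H_j^{-1/2}du$ on $U_j$. This accounts exactly for the factor $\vol_n$. In this coframe, $\delta^*\alpha$ converges to $\alpha$. The contribution of $U_j$ to the dilated form $\partial\lambda_i$ is $O(H_j^{-1/2})$. Its contribution to the dilated function $\lambda_i$ tends to a constant.

So the limit of $\nu$ on $U\times Y$ is given by the formula (\ref{nu}), with $\lambda_i$ replaced by
$$\lambda_i^\infty=\lambda_{\chi_{i,0}}+s_i ,$$
where $\chi_{i,0}$ is the component of $\chi_i$ in $\Lambda_0$, and $s_i\in\R$. To obtain (\ref{gain}), it remains to show that this limit is not identically zero.

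Work near a general point of $U\times S_0$, with local equations $w_i$ for the $E_i$. The function $\lambda_0^\infty$ is real-analytic. For $1\le i\le k_0$, we have $\lambda_i^\infty=-\beta_i\log|w_i|+$ (a real-analytic function), with $\beta_i>0$. The limit of $\nu$ is $\sum_{i\ge0}\lambda_i^\infty\omega_i$, where the $\omega_i$ are real-analytic in the logarithmic frame. The form $\omega_0$ is non-zero, since its residue along $U\times S_0$ is a non-zero multiple of $\alpha$.

The functions $1,\log|w_1|,\dots,\log|w_{k_0}|$ are linearly independent over real-analytic germs. So if the limit of $\nu$ were zero, we would have $\omega_i=0$ for $i\ge1$, and then $\lambda_0^\infty=0$. Thus $\lambda_{\chi_{0,0}}$ would be constant on $Y$, that is, $\chi_0\in\Xi^-$. This contradiction proves (\ref{gain}), and Proposition \ref{bdd}. \qed

\bigskip\noindent
{\bf Remark 3}: i) The proof does not give an effective value of $\epsilon$.

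\smallskip
\qquad ii) The extension classes may vary, but the abelian variety is fixed. Step 1 pairs two independent points of the same $A$, and this has no analogue when $A$ moves. The relative Bogomolov conjecture for non-constant abelian schemes is not addressed here.

\section{Appendix: proof of Proposition \ref{vojta}}

The argument is that of Vojta and Faltings \cite{Fa}; compare \cite{O1}. We use the product theorem in Evertse's form (\cite{Ev}, Corollary). The {\it index} of a polynomial of multidegree $(D_j)$ at a point is the least value of $\sum|\tau_j|/D_j$ over its non-zero Taylor coefficients of multi-order $(\tau_j)$.

\smallskip
{\it Given dimensions $d_j$ and $\eta>0$, there is a $C$ with the following property. Let $F$ be a non-zero multihomogeneous polynomial on $\prod{\mathbb P}^{d_j}$ over a number field $K$, with $D_j/D_{j+1}\ge C$. If $F$ has index $>\eta$ at a point $(u_j)$, then some $u_j$ lies on a proper subvariety of ${\mathbb P}^{d_j}$ of degree $\le C$, defined over an extension of $K$ of degree $\le C$, and of height $\le C(\sum D_i+h(F))/D_j$.}

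\smallskip
By continuity, we may assume that $M=(\theta,\varphi)$ and $M'=(\theta',\varphi')$ are rational. Let $K_n$ be a field of definition of $W_n$ and of the fixed data, of bounded degree in case (b).

In case (a), the $Z_{j,n}$ have height $o(H_j)$, so all arithmetic intersection numbers of gauges are $o(\vol_n)$. Hence (Y) applies to $\bar M_n+\gamma_n$ and $\bar M'_n$, for some constants $\gamma_n\to0$. In case (b), take $M'=0$ and $\gamma_n=-\gamma$, where $\gamma\ge0$ is any number with $[M^{d+1}]>(d+1)\gamma\langle M^d\rangle$. Then (Y) applies to $\bar M_n$ and the constant $\gamma$.

In both cases we get, for almost all $n$, an integer $k$ and a non-zero section $s$ of $k(M_n-M'_n)$ on $W_n$, defined over $K_n$. Its norm is $\le1$ at the finite places and $\le e^{k\gamma_n}$ at the infinite ones. We may replace $s$ by a power. We must show that
\begin{equation}\label{goal}
h_M(z)-h_{M'}(z)+\lim\gamma_n\ge0 .
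\end{equation}

\step{The index of $s$ tends to zero.} Replacing $N$ by a multiple, we may assume that $\varphi\le\varphi_N$, that $\Theta-\theta+\theta'$ is ample, and that $N_j$ is very ample on a compactification of $P_j$. For $k$ large and divisible, Tate's limit gives a section $\sigma$ over $K_n$ of the bundle of class $k\delta^*(\Theta-\theta+\theta')$, non-zero at $\pi(z_n)$, with $\sum_v\log\sup\|\sigma\|_v\le k/n$. Then $s\sigma$ is a bounded section of $kN_n$.

Let $d_j=\dim Z_j$. Choose linear forms $x_{j0},\dots,x_{jd_j}$ over $\Qb$ with no common zero on the closure of $Z_j$, and put $u_j=(x_{ji}/x_{j0})_i$. Since $z_j$ is generic over $k_j$, these functions are local coordinates at $z_j$, and their values are algebraically independent over $k_j$. The other homogeneous coordinates satisfy integral equations over the $x_{ji}$, with coefficients in $F_j$. Hence the function $f=s\sigma/\prod x_{j0}^{k/H_j}$ satisfies
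$$|f|_v\le C_v\prod_j\max(1,|u_j|_v)^{k/H_j},$$
where $\sum_v\log C_v\le o(k)$ in case (a), and $\sum_v\log C_v\le O(k)$ in case (b).

Let $D$ be the degree of the projection $u$ on $W_n$; it is bounded. By the last inequality, the norm $F$ of $f$ down to $K_n(u)$ is a polynomial of multidegree at most $(Dk/H_j)$. Its height is $o(k)$ in case (a) and $O(k)$ in case (b). The quotient $F/f$ is bounded near $z_n$, hence regular there. So $F$ vanishes at $u(z_n)$ to at least the same weighted order as $s$.

Suppose that the index of $F$ did not tend to $0$, and apply the product theorem, ignoring the factors with $d_j=0$. For some $j$, the point $u_j(z_{j,n})$ lies on a proper subvariety of bounded degree. In case (a) this subvariety has height $o(H_j)$. In case (b) it is defined over a field of bounded degree. Either way, the coordinates of $u_j(z_j)$ are algebraically dependent over $k_j$, which is false.

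So if $\tau$ is a multi-order of least weight $\sum|\tau_j|H_j$ with $\partial^\tau s(z_n)\ne0$, then
$$\sum|\tau_j|H_j=o(k).$$
Here $\partial^\tau$ denotes the Taylor coefficient in the coordinates $u$. By minimality, $\partial^\tau s(z_n)$ is a well-defined element of the fibre at $\pi(z_n)$ of the symmetric bundle $L$ of class $k\delta^*(\theta-\theta')$.

\step{Cauchy's inequality.} Fix $\eta>0$. The canonical metrics on a basis of $\NS(A)_\Q$, and on the $L_\chi$ for a basis of $\Lambda$, are uniform limits of roots of quotients of Weil metrics, with equality at almost all places. Morphisms between projective varieties are Lipschitz at every place, with constant $1$ at almost all places. So there are finitely many fixed rational functions $g$ on each $V_j$, including affine coordinates, and numbers $\rho_v\le1$ and $\eta_v\ge0$, with the following properties. We have $\rho_v=1$ and $\eta_v=0$ for almost all $v$, and $\sum\eta_v\le\eta$. On any $v$-adic polydisc around $z_n$ on which all $|g/g(z_n)-1|_v<\rho_v$, the function $\lambda_v$ varies by at most $\eta_v$, and each bundle of the basis has an analytic generator whose logarithmic norm varies by at most $\eta_v$.

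Each $g$ satisfies a minimal equation over $F_j[u_j]$. Its derivative with respect to $g$ is non-zero at $z_j$, and all its Taylor coefficients at $z_j$ have height $O(H_j)$. The implicit function theorem therefore gives such polydiscs $|u_j-u_j(z_n)|_v\le r_{j,v}\le1$, with
$$\sum_v\log(1/r_{j,v})=O_\eta(H_j).$$

The coordinates of $L$ in our basis are $O(k)$, and the functions $\varphi\circ\delta$ and $\varphi'\circ\delta$ are uniformly Lipschitz. Put $\gamma_{n,v}=\gamma_n$ at the infinite places and $\gamma_{n,v}=0$ elsewhere. Cauchy's inequality, for the canonical metric of $L$, reads
$$\log\|\partial^\tau s(z_n)\|_v\le k(\varphi-\varphi')(\delta\lambda_v(z_n))+k\gamma_{n,v}+O(k\eta_v)+\sum_j|\tau_j|\log(1/r_{j,v}).$$
The sum of the left sides over all places is $-\hat h_L(\pi z_n)$. Divide by $k$, take the limit in $n$, and let $\eta\to0$. This gives (\ref{goal}). \qed

\noindent
{\it AMS Classification}: 11G50, 14G40, 11G18, 14K15.

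\noindent
{\it Key words}: Bogomolov conjecture, Zilber--Pink conjecture, Poincar\'e bi-extensions, Ribet sections, semi-abelian schemes, canonical heights.

\end{document}
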